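\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{remark}{\medskip\noindent{\it Remark.} }{\medskip}
\newcommand\R{\mathbb R}
\newcommand\T{\mathcal T}
\newcommand\Pol{\mathcal P}
\newcommand\Z{\mathfrak Z}
\newcommand\Bf{\mathfrak B}
\newcommand\Hf{\mathfrak H}
\newcommand\eps{\epsilon}
\newcommand\diam{\operatorname{diam}}
\newcommand\grad{\operatorname{grad}}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}
\title[Finite element exterior calculus in $L^p$]{Finite element exterior calculus:\\ from $L^2$ to $L^p$ stability on shape regular meshes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The stability theory of finite element exterior calculus holds on every shape regular mesh, but it is a theory in $L^2$. We extend it to $L^p$. The domain is any Lipschitz polyhedron, the coefficients may jump, and $p$ is any exponent for which the continuous Hodge decomposition is bounded. In two and three dimensions we prove that the discrete Hodge decomposition is bounded in $L^p$ uniformly over \emph{all} shape regular meshes, however strongly graded, once the polynomial degree exceeds a threshold independent of the mesh. In every dimension and for every degree we prove the same on quasi-uniform and mildly graded meshes. The range of exponents is optimal. On convex polyhedra we also obtain best approximation in the maximum norm, up to one logarithm, for high degree on all shape regular meshes. The results without grading conditions appear to be new even for Poisson's equation. They rest on a superapproximation property, uniform in the degree, which comes from a logarithmic cutoff and Hilbert's inequality.
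\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
A good discretization inherits the a priori estimates of the problem it replaces. Arnold, Falk, and Winther \cite{acta,afw} showed that for the Hodge Laplacian, and for estimates in $L^2$, this follows from two facts: the finite element spaces form a subcomplex of the de~Rham complex, and there is a bounded cochain projection onto it. Their theory requires only a Lipschitz domain and a shape regular mesh. It therefore covers the strongly graded meshes produced by adaptive algorithms.

Nonlinear problems, rough data, and pointwise error control call for estimates in $L^p$. Here much less is known. The classical results concern mostly scalar equations on smooth or convex domains, and they assume that the mesh size is nearly constant or varies slowly. In this paper we show that the discrete problem inherits every $L^p$ bound of the continuous Hodge decomposition, and that for elements of sufficiently high degree it does so under the mesh hypothesis of the $L^2$ theory.

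\subsection{Stability in $L^p$}
Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz polyhedron. Let $V^j$ be $H\Lambda^j(\Omega)$ for all $j$ (the \emph{natural} case), or its subspace with vanishing trace for all $j$ (the \emph{essential} case). Fix $1\le k\le n-1$, and let $\Z$ be the space of closed forms in $V^k$. We use the inner product
\[
\<u,v\>=\int_\Omega a u\cdot v\,dx .
\]
The coefficient $a$ is symmetric, uniformly positive definite, and Lipschitz on each member of a partition of $\Omega$ into finitely many polyhedra. The meshes need not respect this partition.

A simplicial triangulation of $\Omega$ is called \emph{$\kappa$-regular} if the diameter $h_T$ of each element is at most $\kappa$ times its inradius. Given such a triangulation $\T_h$ and $r\ge0$, let $\Z_h\subset\Z$ consist of the forms that are piecewise polynomials of degree at most $r$. These are the closed forms of $\Pol_{r+1}^-\Lambda^k(\T_h)\cap V^k$ and, for $r\ge1$, of $\Pol_r\Lambda^k(\T_h)\cap V^k$ \cite[Theorem~5.4]{afw}. Denote by
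\[
P:L^2\Lambda^k\to\Z,\qquad P_h:L^2\Lambda^k\to\Z_h
\]
the orthogonal projections. For example, if $k=1$ and $\Omega$ is contractible, then $P_h\grad u=\grad u_h$, where $u_h$ is the Galerkin approximation of $u$ by Lagrange elements of degree $r+1$. For $k=n-1$, the operator $P_h$ governs the flux error of the Raviart--Thomas and Brezzi--Douglas--Marini methods. For $k=2$ and $n=3$, it also governs the error in the curl for edge elements.

\begin{thm}\label{main}
Let $1<p<\infty$, suppose that $P$ is bounded on $L^p$, and let $\kappa$ be given.

{\rm(a)} Let $n=2$ or $3$. There is $r_0=r_0(\Omega,a,p,\kappa)$ such that, for each $r\ge r_0$ and every $\kappa$-regular mesh $\T_h$,
\begin{equation}\label{stab}
\|P_hf\|_{L^p}\le C\|f\|_{L^p},
\end{equation}
with $C=C(\Omega,a,p,\kappa,r)$.

{\rm(b)} Let $n\ge2$ and $r\ge0$ be arbitrary. There is $N=N(\Omega,a,p,\kappa,r)$ with the following property. If $\T_h$ and $\T$ are $\kappa$-regular, and
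\[
Nh_\tau\le h_T\le\Gamma h_\tau\quad\text{whenever $\tau\in\T_h$ meets $T\in\T$},
\]
then \eqref{stab} holds with $C=C(\Omega,a,p,\kappa,r,\Gamma)$.

Conversely, if \eqref{stab} holds uniformly along a sequence of $\kappa$-regular meshes whose mesh size tends to zero, then $P$ is bounded on $L^p$.
\end{thm}

The mesh $\T$ in (b) serves only to express mild grading. For a quasi-uniform family we take a suitable uniform refinement of one fixed triangulation. (When $h$ is too large for this, \eqref{stab} follows from inverse inequalities.) Part (b) also covers the usual algebraically graded meshes, and every shape regular mesh after a fixed number of uniform refinements.

For $a=I$, the operator $P$ is bounded for $2n/(n+1)\le p\le2n/(n-1)$, and slightly beyond, on every Lipschitz polyhedron \cite{mm}. It is bounded for all $1<p<\infty$ if $\Omega$ is convex and $n\le3$ \cite{fromm,geng-shen}. At the endpoint $p=\infty$ we have the following.

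\begin{thm}\label{maxnorm}
Let $\Omega$ be a convex polygon or polyhedron, $n\le3$, and let $a=I$. There is $r_0=r_0(\Omega,\kappa)$ such that, for each $r\ge r_0$ and every $\kappa$-regular mesh,
\[
\|P_hf\|_{L^\infty}\le C(\Omega,\kappa,r)\,\ell_h\|f\|_{L^\infty},\qquad
\ell_h=1+\log\frac{\diam\Omega}{\min_Th_T}.
\]
\end{thm}

In particular, for the Dirichlet or Neumann problem for Poisson's equation and Lagrange elements of degree $r+1$,
\[
\|\grad(u-u_h)\|_{L^\infty}\le C\ell_h\inf_{v_h}\|\grad(u-v_h)\|_{L^\infty}
\]
with no restriction on the grading.

\subsection{The contents of this paper}
In Section~\ref{sec:patch} we isolate two properties of the spaces $\Z_h$, superapproximation and approximation. In Section~\ref{sec:stab} we show that they imply Theorem~\ref{main}, and in Section~\ref{sec:verify} we verify them. Section~\ref{sec:hl} draws the consequences for the mixed method for the Hodge Laplacian. Section~\ref{sec:max} proves Theorem~\ref{maxnorm}.

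\subsection{Antecedents and related approaches}
Stability of the Ritz projection in $W^{1,p}$, $2\le p\le\infty$, was proved by Rannacher and Scott \cite{rs} for convex polygons. Guzm\'an, Leykekhman, Rossmann, and Schatz \cite{glrs} treated convex polyhedra. Both assume quasi-uniform meshes, as does Dur\'an's $L^p$ analysis of mixed methods \cite{duran}. For rough coefficients there is a perturbation argument which applies to $p$ near $2$ \cite[Chapter~8]{bs}.

The closest earlier work on graded meshes is that of Eriksson \cite{eriksson} and of Demlow, Leykekhman, Schatz, and Wahlbin \cite{dlsw}. The latter authors prove $W^{1,\infty}$ best approximation for Poisson's equation on convex domains, under a smallness condition on the gradient of the mesh size function which shape regularity does not imply. Local energy estimates do hold on all shape regular meshes \cite{dgs}, but they leave a pollution term uncontrolled. For the $L^2$ projection onto Lagrange elements, Diening, Storn, and Tscherpel \cite{dst} showed that a higher degree permits a stronger grading, up to a bounded ratio. We know of no earlier bound for the Ritz or Hodge projections that holds on all shape regular meshes when $p$ is far from $2$.

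Several of our tools are borrowed. Superapproximation combined with duality goes back to Nitsche and Schatz \cite{ns}. The idea that a problem inherits large scale regularity from a limiting problem comes from homogenization \cite{al}; see also \cite{shen}. The decomposition in Lemma~\ref{decomp} is Weil's \v Cech--de~Rham argument \cite{bott-tu}, which Falk and Winther \cite{fw} used for finite element forms. The logarithmic cutoff is suggested by the commutator theorem of Coifman, Rochberg, and Weiss \cite{crw}. Part (a) of Theorem~\ref{main} also relies on the degree-robust patch estimates of \cite{bps,ev15,ev20,cfv}.

\subsection{Highlights and limitations}
\begin{itemize}
\item The only regularity assumed in Theorem~\ref{main} is the $L^p$ bound that is to be inherited. No Green's function or $W^{2,p}$ estimate is used.
\item Classical superapproximation gains a factor $h$ from a smooth cutoff, and gains nothing when the cutoff varies across a single element. Lemma~\ref{cutoff} gains an arbitrarily small factor across a single element, for all degrees at once.
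\item The thresholds $r_0$ and $N$ come from compactness and are not explicit. We do not decide whether low degrees really need a grading condition, or whether the logarithm in Theorem~\ref{maxnorm} can be removed for closed $f$. The restriction $n\le3$ in Theorem~\ref{main}(a) enters only through the cited Theorem~\ref{patch}.
\end{itemize}

\section{Closed forms and their approximation}\label{sec:patch}
We treat the two parts of Theorem~\ref{main} together. In case (a) we set $\T=\T_h$, and we call the pair $(\T,\Z_h)$ \emph{$N$-resolving} if $r\ge N$. In case (b) we call it $N$-resolving if $Nh_\tau\le h_T$ whenever $\tau\in\T_h$ meets $T\in\T$. All meshes are $\kappa$-regular. Constants, including those hidden in $\lesssim$, may depend on $\Omega$, $a$, and $\kappa$, and in case (b) on $r$. In case (a) they do not depend on $r$ unless we say so.

\subsection{Basic definitions}
We write $\|\cdot\|_D$ for the unweighted $L^2$ norm on $D$, and omit $D$ when it is $\Omega$. If $D$ is a union of elements of $\T$, then $D^+$ is the union of the elements that touch it. Let $\Pi_m$ be the unweighted $L^2$ projection onto forms that are polynomials of degree at most $m$ on each $T\in\T$, with no continuity imposed.

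For $1\le p\le\infty$, let $\tn v_p$ be the $L^p$ norm of the function equal to $|T|^{-1/2}\|v\|_T$ on each $T\in\T$. It is finite for all $v\in L^2$. H\"older's inequality gives
\[
|\<u,v\>|\lesssim\tn u_p\tn v_{p'},\qquad
\tn v_p\le\|v\|_{L^p}\ \ (p\ge2),\qquad
\|v\|_{L^p}\le\tn v_p\ \ (p\le2),
\]
and scaling gives $\tn{\Pi_mv}_p\le C_m\|v\|_{L^p}$. Neighboring elements have comparable sizes and are bounded in number. Hence replacing $\|v\|_T$ by $\|v\|_{T^+}$ changes $\tn v_p$ by a bounded factor. This is how we shall sum local estimates.

\subsection{Stars and local potentials}
For a simplex $\sigma$ of $\T$, let $\omega_\sigma$ be the interior of the union of the elements containing $\sigma$, and let $h_\sigma=\diam\omega_\sigma$. Let $V^j(\omega_\sigma)$ be $H\Lambda^j(\omega_\sigma)$; in the essential case we require the trace to vanish on those $(n-1)$-simplices in $\partial\Omega$ that contain $\sigma$.

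For a vertex $z$, let $\lambda_z$ be the hat function. Let $V^j_z$ consist of the forms in $V^j(\omega_z)$ whose trace also vanishes on the faces opposite to $z$. Extended by zero, these belong to $V^j$. We write $\Z_z\subset\Z$ for the closed forms in $V_z^k$.

Only finitely many combinatorial types of stars occur, even when the boundary faces are marked. We fix a \emph{reference star} of each type. After rescaling, every star is the image of its reference star under a piecewise affine map that is uniformly bi-Lipschitz. The pullback commutes with $d$ and $\Pi_m$, and it preserves hat functions and vanishing traces.

Since $\bar\Omega$ is a piecewise linear manifold, each closed star is a piecewise linear ball. The boundary faces containing $\sigma$, if there are any, form a ball in its boundary. So a reference star is bi-Lipschitz equivalent to a half ball, with these faces corresponding to the flat side. The regularized Poincar\'e operator \cite{cm}, preceded by odd reflection when a trace must vanish, gives a compact right inverse of $d$ there.

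Transplanting it, we obtain for $j\ge1$ linear maps $K_\sigma$ from the closed forms in $V^j(\omega_\sigma)$ to $V^{j-1}(\omega_\sigma)$ with
\[
dK_\sigma w=w,\qquad \|K_\sigma w\|_{\omega_\sigma}\lesssim h_\sigma\|w\|_{\omega_\sigma}.
\]
On each reference star, extend $K_\sigma$ to $L^2$ by composing with the orthogonal projection onto its domain. By compactness, $K_\sigma(I-\Pi_m)\to0$ in norm. Thus for each $\eta>0$ there is $m$ such that
\begin{equation}\label{compact}
h_z^{-1}\|K_zw\|_{\omega_z}\le\eta\|w\|_{\omega_z}+C\|\Pi_mw\|_{\omega_z}.
\end{equation}

\subsection{Two properties of the discrete spaces}
For $M>0$ define
\begin{equation}\label{chi}
\chi(t)=\frac1M\int_{e^{-M}}^1\frac t{t+s}\,\frac{ds}s,\qquad\chi_z=\chi(\lambda_z).
\end{equation}
The function $\chi$ is smooth on $[0,1]$, with $\chi(0)=0$ and $0\le\chi\le1$. Moreover $\chi(t)\ge1/(n+2)$ for $t\ge1/(n+1)$. Hence
\begin{equation}\label{cover}
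\sum_z\chi_z\ge\frac1{n+2}
\end{equation}
for every $M$.

\begin{prop}\label{two}
For each $\eps>0$ there are $M$ and $C_\eps$, and then for each $m$ there is $N$, such that every $N$-resolving pair has the following properties.

{\rm(S)} If $F\in\Z_h$ and $w\in\Z_z$, there is $G\in\Z_h$, supported in $\omega_z^+$, with
\[
\|G-\chi_zF\|\le\eps\|F\|_{\omega_z^+}+C_\eps\|w-\chi_zF\|.
\]

{\rm(A)} If $w\in\Z$, there is $w_h\in\Z_h$ with
\[
\|w-w_h\|_T\le\eps\|w\|_{T^{++}}+C_\eps\|(I-\Pi_m)w\|_{T^{++}},\qquad T\in\T.
\]
\end{prop}

We prove this in Section~\ref{sec:verify}. First we show what it implies.

\section{Stability of the discrete Hodge projection}\label{sec:stab}
The proof of Theorem~\ref{main} splits $P_hf$ into two parts. The part that oscillates within the elements of $\T$ is controlled locally by (S). The remaining part is compared with the continuous problem by duality and (A).

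\subsection{A local estimate}
\begin{lem}\label{local}
For each $\eps>0$ there are $m$, $N$, and $C_\eps$ such that, if $(\T,\Z_h)$ is $N$-resolving and $F=P_hf$, then
\[
\|F\|_T\le\eps\|F\|_{T^{++}}+C_\eps\bigl(\|f\|_{T^{++}}+\|\Pi_mF\|_{T^{++}}\bigr),\qquad T\in\T.
\]
The same estimate holds for $F=Pf$.
\end{lem}

\begin{proof}
Let $0<\theta<1$, and take $M$ and $N$ from Proposition~\ref{two} with $\theta$ in place of $\eps$. For a vertex $z$ put
\[
w=d(\chi_zK_zF)=\chi_zF+d\chi_z\wedge K_zF\in\Z_z .
\]
Let $G$ be given by (S); if $F=Pf$, take $G=w$. In the rest of this paragraph, norms are over $\omega_z^+$. We have $|d\chi_z|\le C_M/h_z$. So \eqref{compact}, with $\eta$ small in terms of $\theta$, gives an $m=m(\theta)$ for which
\[
\|G-\chi_zF\|\le2\theta\|F\|+C_\theta\|\Pi_mF\|.
\]
In particular $\|G\|\le C_\theta\|F\|$. Since $\<F,G\>=\<f,G\>$,
\begin{align*}
\<F,\chi_zF\>&=\<F,\chi_zF-G\>+\<f,G\>\\
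&\le C\theta\|F\|^2+C_\theta\bigl(\|\Pi_mF\|+\|f\|\bigr)\|F\|\\
&\le C\theta\|F\|^2+C_\theta\bigl(\|\Pi_mF\|^2+\|f\|^2\bigr),
\end{align*}
where $C$ does not depend on $\theta$.

Sum over the vertices of $T$, use \eqref{cover}, and take $\theta$ to be a small multiple of $\eps^2$.
\end{proof}

We fix $\eps$ so small that, when these estimates are summed, the first term on the right can be absorbed. This fixes $m$, and gives for all $1\le p\le\infty$
\begin{equation}\label{global}
\tn F_p\lesssim\tn f_p+\tn{\Pi_mF}_p,\qquad F=P_hf\ \text{ or }\ F=Pf .
\end{equation}

\subsection{The dual problem}
Let $g=\Pi_mg$ be a piecewise polynomial, and set $w=P(a^{-1}g)$. Thus
\begin{equation}\label{dual}
w\in\Z,\qquad\<w,v\>=\int_\Omega g\cdot v\,dx,\quad v\in\Z .
\end{equation}

\begin{lem}\label{regular}
For each $\eta>0$ there is $m'$, independent of $\T$ and $g$, such that
\[
\|(I-\Pi_{m'})w\|_T\le\eta\bigl(\|w\|_{T^+}+\|g\|_{T^+}\bigr),\qquad T\in\T .
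\]
\end{lem}

\begin{proof}
Since $w=\sum_z\lambda_zw$, it suffices to bound $\|(I-\Pi_{m'})(\lambda_zw)\|$ by $\eta$ times $\|w\|_{\omega_z}+\|g\|_{\omega_z}$. Rescale and pull back to the reference star, keeping the same letters. There $w\in V^k(\omega_z)$ is closed, $g$ is piecewise of degree $m$, and
\[
\int aw\cdot dv=\int g\cdot dv,\qquad v\in V_z^{k-1}.
\]
The transformed coefficients $a$ are uniformly bounded and uniformly positive definite. They have uniformly bounded variation on each simplex, and so range over a precompact subset of $L^1$. As $\Pi_{m'}\to I$ uniformly on precompact subsets of $L^2$, we need only show that the forms $\lambda_zw$ with $\|w\|+\|g\|\le1$ make up such a set.

Take a sequence of triples $(w_j,a_j,g_j)$. Along a subsequence, $w_j\rightharpoonup w$ weakly, $a_j$ converges almost everywhere, and $g_j$ converges in $L^2$. Put $e_j=w_j-w$ and $u_j=K_ze_j$. By compactness, $u_j\to0$ in $L^2$. Testing with $v=\lambda_zu_j$ gives
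\[
\int\lambda_za_je_j\cdot e_j=\int(g_j-a_jw)\cdot d(\lambda_zu_j)-\int a_je_j\cdot(d\lambda_z\wedge u_j).
\]
Here $g_j-a_jw$ converges strongly in $L^2$ and $d(\lambda_zu_j)\rightharpoonup0$. Both terms on the right therefore tend to zero, and $\lambda_ze_j\to0$ in $L^2$.
\end{proof}

Given $\eps>0$, take $C_\eps$ from Proposition~\ref{two}. Choose $m'$ from Lemma~\ref{regular} with $\eta=\eps/C_\eps$, and then choose $N$ so that (A) holds with $m'$. We obtain $w_h\in\Z_h$ with
\begin{equation}\label{dualerr}
\tn{w-w_h}_q\lesssim\eps\bigl(\tn w_q+\tn g_q\bigr),\qquad1\le q\le\infty .
\end{equation}
The hidden constant does not depend on $\eps$.

\subsection{Proof of Theorem~\ref{main}}
Both $P$ and $P_h$ are self-adjoint for $\<\cdot\,,\cdot\>$, so each is bounded on $L^p$ exactly when it is bounded on $L^{p'}$. We may therefore assume $p\ge2$. In this proof, constants may also depend on the $L^p$ norm of $P$.

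Let $F=P_hf$. Multiplying $\Pi_mF$ by a suitable constant on each element, we find $g=\Pi_mg$ with
\[
\tn g_{p'}\le1,\qquad\int_\Omega F\cdot g\,dx=\tn{\Pi_mF}_p .
\]
Let $w$ solve \eqref{dual}. By \eqref{global} for the continuous projection, and by the hypothesis on $P$,
\[
\tn w_{p'}\lesssim\tn g_{p'}+\tn{\Pi_mw}_{p'}\lesssim1+\|w\|_{L^{p'}}\lesssim1+\|g\|_{L^{p'}}\lesssim1 .
\]
Now $F\in\Z$ and $\<F-f,w_h\>=0$. So \eqref{dualerr}, with $\eps\le1$, gives
\[
\tn{\Pi_mF}_p=\<F,w\>=\<f,w_h\>+\<F,w-w_h\>\lesssim\tn f_p+\eps\tn F_p .
\]
Insert this in \eqref{global} and fix $\eps$ small enough to absorb the last term. This determines $N$, which in case (a) is $r_0$. We conclude that
\[
\tn F_p\lesssim\tn f_p\le\|f\|_{L^p}.
\]
Finally, the inverse inequality on the elements of $\T_h$ gives $\|F\|_{L^p}\le C\tn F_p$. Here $C$ depends on $r$, and in case (b) on $\Gamma$. This proves \eqref{stab}.

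For the converse, the cochain projections of \cite{afw,cw} show that $\Z_h$ approximates every element of $\Z$. Hence $P_hf\to Pf$ in $L^2$, and Fatou's lemma transfers the bound to $P$.\qed

\section{Superapproximation and approximation}\label{sec:verify}
We now prove Proposition~\ref{two}. For fine meshes it follows from the standard commuting quasi-interpolant. For high degrees a new argument is needed.

\subsection{Fine meshes}
Consider case (b). Let $\Lambda_h=\Pol_{r+1}^-\Lambda^k(\T_h)\cap V^k$, and for $\tau\in\T_h$ let $\tau^*$ be the union of the elements of $\T_h$ touching $\tau$. For each small $\theta>0$, smoothing followed by canonical interpolation gives a linear map $Q:L^2\Lambda^k\to\Lambda_h$ that takes $\Z$ into $\Z_h$ and satisfies
\begin{equation}\label{Q}
\|Qv\|_\tau\le C_\theta\|v\|_{\tau^*}\quad(v\in L^2),\qquad
\|v-Qv\|_\tau\le C\theta\|v\|_{\tau^*}\quad(v\in\Lambda_h).
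\end{equation}
See \cite[Section~5.5]{afw}, and \cite{cw,licht1,licht2} for the local bounds and the boundary conditions. We take $N$ so large that two layers of fine elements around any $T\in\T$ lie in $T^+$.

For (S), take $M=1$ and $G=Qw$, so that
\[
G-\chi_zF=Q(w-\chi_zF)+(Q-I)(\chi_zF).
\]
The first term is bounded by $C_\theta\|w-\chi_zF\|$. On $\tau^*$, the function $\chi_z$ differs from a constant in $[0,1]$ by $O(1/N)$. So \eqref{Q} bounds the second term on $\tau$ by $(C\theta+C_\theta/N)\|F\|_{\tau^*}$. Choosing first $\theta$ and then $N$ gives (S).

For (A), let $q=\Pi_mw$. Let $v\in\Lambda_h$ be the Cl\'ement interpolant of $q$, with the boundary degrees of freedom set to zero in the essential case. If $\tau^*$ lies in the interior of $T$, then $|q-v|\le C_mN^{-1}\|q\|_{L^\infty(T)}$ on $\tau$, because constants are reproduced. The other fine elements meeting $T$ have total volume $O(|T|/N)$, and on them $|v|\lesssim\|q\|_{L^\infty(T^+)}$. Hence
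\[
\|w-v\|_{T^+}\le\|(I-\Pi_m)w\|_{T^+}+C_mN^{-1/2}\|w\|_{T^{++}} .
\]
With $w_h=Qw$ we have $w-w_h=(I-Q)(w-v)+(I-Q)v$. By \eqref{Q},
\[
\|w-w_h\|_T\le C_\theta\|w-v\|_{T^+}+C\theta\|w\|_{T^+}.
\]
Choosing first $\theta$ in terms of $\eps$, and then $N$ in terms of $\theta$ and $m$, gives (A).

\subsection{A logarithmic cutoff}
Multiplying a polynomial of degree $r$ by a barycentric coordinate can move a fixed fraction of its norm beyond degree $r$, however large $r$ is. The cutoff \eqref{chi} avoids this.

\begin{lem}\label{cutoff}
Let $T$ be an $n$-simplex and $\lambda$ one of its barycentric coordinates. For all $r\ge0$ and all $q\in\Pol_r(T)$,
\[
\|(I-\Pi_r)(\chi(\lambda)q)\|_T\le\frac\pi M\|q\|_T .
\]
\end{lem}

\begin{proof}
Write $x=tz+(1-t)y$, where $t=\lambda(x)$, $z$ is the vertex at which $\lambda=1$, and $y$ lies on the opposite face. Then $dx$ is a constant multiple of $(1-t)^{n-1}dt\,dy$. Let $Y_j$ be the space of orthogonal polynomials of degree $j$ on that face. There is the familiar orthogonal decomposition
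\[
\Pol_r(T)=\bigoplus_{j=0}^r(1-t)^j\,\Pol_{r-j}(t)\otimes Y_j ,
\]
and multiplication by $\chi(t)$ does not affect the factor $Y_j$. It therefore suffices to prove the estimate for polynomials of degree $\nu=r-j$ in one variable, with the measure $d\mu=(1-t)^b\,dt$ on $(0,1)$, where $b=2j+n-1$.

Let $\phi_i$ be the orthonormal Jacobi polynomials for $\mu$, with $\phi_i(0)>0$. Their zeros lie in $(0,1)$, and
\begin{gather*}
\phi_i(0)^2=2i+b+1,\\
-\bigl(t(1-t)^{b+1}\phi_i'\bigr)'=\beta_i(1-t)^b\phi_i,\qquad\beta_i=i(i+b+1).
\end{gather*}
Fix $i>l$, and for $s>0$ set
\[
c(s)=\int\frac t{t+s}\,\phi_i\phi_l\,d\mu .
\]
The polynomials $(\phi_l(t)-\phi_l(-s))/(t+s)$ and $(\phi_i(t)-\phi_i(-s))/(t+s)$ have degree less than $i$. By orthogonality,
\[
c(s)=-s\int\frac{\phi_i\phi_l}{t+s}\,d\mu
=-s\,\frac{\phi_l(-s)}{\phi_i(-s)}\int\frac{\phi_i^2}{t+s}\,d\mu<0 .
\]
Since $c$ has one sign, and since
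\[
\int_0^\infty\Bigl(\frac t{t+s}-\frac1{1+s}\Bigr)\frac{ds}s=\log t,
\]
it follows that
\begin{equation}\label{dominate}
\Bigl|\int\chi\,\phi_i\phi_l\,d\mu\Bigr|\le\frac1M\int_0^\infty|c(s)|\,\frac{ds}s
=\frac1M\Bigl|\int\phi_i\phi_l\log t\,d\mu\Bigr| .
\end{equation}

The last integral can be computed. The differential equation and an integration by parts give
\[
(\beta_i-\beta_l)\int\phi_i\phi_l\log t\,d\mu=\int_0^1(1-t)^{b+1}(\phi_i'\phi_l-\phi_i\phi_l')\,dt=-\phi_i(0)\phi_l(0).
\]
For the second equality, integrate the term with $\phi_i'$ by parts. Each remaining integral pairs $\phi_i$, with respect to $\mu$, with a polynomial of degree at most $l$, and so vanishes.

Now $\beta_i-\beta_l=(i-l)(i+l+b+1)$, while $\phi_i(0)\phi_l(0)\le i+l+b+1$. Thus \eqref{dominate} is at most $1/(M(i-l))$. The matrix of $(I-\Pi_\nu)\chi\Pi_\nu$ has indices $i>\nu\ge l$. It is therefore dominated entry by entry by $1/M$ times a part of the Hilbert matrix $\bigl(1/(i'+l'+1)\bigr)_{i',l'\ge0}$, whose norm on $\ell^2$ is $\pi$.
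\end{proof}

\subsection{High degrees}\label{subsec:high}
Consider case (a), where $\T=\T_h$. We use the following published result. For $n=2$ see \cite{bps,ev15}. For $n=3$ see \cite{ev20,cfv}; it is the constrained minimization theorem of \cite{cfv} in $H(\operatorname{curl})$ and $H(\operatorname{div})$, with zero constraint.

\begin{thm}\label{patch}
Let $n\le3$, and let $q$ be a $k$-form on $\omega_z$ that is piecewise polynomial of degree at most $r$, possibly discontinuous. Then
\[
\min_{G\in\Z_z\cap\Z_h}\|q-G\|_{\omega_z}\le C\min_{w\in\Z_z}\|q-w\|_{\omega_z},
\]
where $C$ depends only on $\kappa$.
\end{thm}

Taking $q=\Pi_rw$, we see that each $w\in\Z_z$ has an approximation $G\in\Z_z\cap\Z_h$ with
\begin{equation}\label{lg}
\|w-G\|\lesssim\|(I-\Pi_r)w\| .
\end{equation}
Apply Lemma~\ref{cutoff} to the components of $F$. For this $G$ we get
\[
\|G-\chi_zF\|\lesssim\|w-\chi_zF\|+\|(I-\Pi_r)(\chi_zF)\|\le\|w-\chi_zF\|+\frac\pi M\|F\|_{\omega_z}.
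\]
For large $M$ this is (S), and it holds for every $r$.

\begin{remark}
Here $G\in\Z_z$. So in case (a) the proof of Lemma~\ref{local} uses only two facts at each vertex $z$ of $T$: that $F$ is a closed piecewise polynomial of degree $r$ in $V^k(\omega_z)$, and that $F-f\perp\Z_z\cap\Z_h$. We shall need this in Section~\ref{sec:max}.
\end{remark}

To prove (A), we split a closed form into local pieces.

\begin{lem}\label{decomp}
Each $w\in\Z$ can be written $w=w_0+\sum_zw_z$, where $w_0\in\Z$ is piecewise constant and $w_z\in\Z_z$. Moreover, given $\eps$ and $m$, there is $N$ such that for $r\ge N$
\[
\|(I-\Pi_r)w_z\|\le\eps\|w\|_{\omega_z^+}+C\|(I-\Pi_m)w\|_{\omega_z^+},
\]
with $C$ independent of $\eps$ and $m$.
\end{lem}

\begin{proof}
Consider families $\alpha=(\alpha_{z_0\dots z_j})$ that are alternating in the vertices of the $j$-simplices $\sigma=[z_0,\dots,z_j]$, with $\alpha_\sigma$ a form in $V(\omega_\sigma)$. Let $\partial$ be the \v Cech coboundary, and put
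\[
W\alpha=\sum_{(z_0,\dots,z_j)}\lambda_{z_0}\,d\lambda_{z_1}\wedge\dots\wedge d\lambda_{z_j}\wedge\alpha_{z_0\dots z_j}.
\]
The factor $\lambda_{z_0}\,d\lambda_{z_1}\wedge\dots\wedge d\lambda_{z_j}$ has zero trace on each face that does not contain $\sigma$. So each summand, extended by zero, lies in $V_{z_0}$. From $\sum\lambda_z=1$ and $\sum d\lambda_z=0$ we get
\[
dW\alpha=W\partial\alpha+(-1)^jWd\alpha .
\]

Define $\alpha^0_z=K_zw$, and $\alpha^j_\sigma=K_\sigma(\partial\alpha^{j-1})_\sigma$ for $1\le j\le k-1$. This makes sense because $\partial\alpha^{j-1}$ is closed, by induction. We have $w=Wd\alpha^0$ and $d\alpha^j=\partial\alpha^{j-1}$. Using the identity above $k$ times, we find
\[
w=\sum_{j=0}^{k-1}\pm\,dW\alpha^j\ \pm\ W\partial\alpha^{k-1}.
\]
The members of $\partial\alpha^{k-1}$ are closed $0$-forms, that is, constants. The last term, which we call $w_0$, is therefore a Whitney form. It belongs to $\Z$, as the other terms do, and hence it is piecewise constant. Let $w_z$ collect the remaining terms with $z_0=z$. Then $w_z\in\Z_z$.

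The form $w_z$ depends linearly on the restriction of $w$ to $\omega_z^+$; write $w_z=L_zw$. For $\sigma\ni z$ we have
\[
\|\alpha^j_\sigma\|+h_z\|d\alpha^j_\sigma\|\lesssim h_z^{j+1}\|w\|_{\omega_z^+},
\]
so $L_z$ is uniformly bounded in $L^2$.

Pull back each element of $\omega_z^+$ to a reference simplex. Then $L_z$ becomes one of finitely many fixed operators, which we extend boundedly to all of $L^2$. Write $w_z=L_z\Pi_mw+L_z(I-\Pi_m)w$. Since $L_z\Pi_m$ has finite rank, $(I-\Pi_r)L_z\Pi_m\to0$ in norm as $r\to\infty$. This proves the estimate.
\end{proof}

Approximate each $w_z$ by $G_z$ as in \eqref{lg}, and set $w_h=w_0+\sum_zG_z\in\Z_h$. Then
\begin{equation}\label{pieces}
w-w_h=\sum_ze_z,\quad e_z\in\Z_z,\qquad
\|e_z\|\lesssim\eps\|w\|_{\omega_z^+}+\|(I-\Pi_m)w\|_{\omega_z^+}.
\end{equation}
This implies (A), and completes the proof of Proposition~\ref{two}.

\section{Approximation of the Hodge Laplacian}\label{sec:hl}
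Let $(\Lambda_h,d)$ be any of the finite element de~Rham subcomplexes of \cite{afw}, with a coefficient as above in each degree. In this section $0\le k\le n$ is arbitrary. We use the discrete Hodge decomposition $\Lambda_h^j=\Bf_h^j\oplus\Hf_h^j\oplus\Z_h^{j\perp}$ and the bilinear form of the mixed method,
\[
B(\sigma,u,q;\tau,v,s)=\<\sigma,\tau\>-\<d\tau,u\>+\<d\sigma,v\>+\<du,dv\>+\<v,q\>-\<u,s\>,
\]
on $X_h=\Lambda_h^{k-1}\times\Lambda_h^k\times\Hf_h^k$. We set
\[
\|(\sigma,u,q)\|_p=\|\sigma\|_{L^p}+\|d\sigma\|_{L^p}+\|u\|_{L^p}+\|du\|_{L^p}+\|q\|_{L^p}.
\]

\begin{thm}\label{hodge}
Let $1<p<\infty$. Suppose that the three continuous Hodge projections are bounded on $L^p$ in the degrees $k-1$, $k$, and $k+1$, and that the discretization is as in Theorem~\ref{main}{\rm(a)} or {\rm(b)} in these degrees. Then the three discrete Hodge projections are uniformly bounded on $L^p$ in these degrees, and
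\[
\|x\|_p\le C\sup_{0\ne y\in X_h}\frac{B(x;y)}{\|y\|_{p'}},\qquad x\in X_h .
\]
\end{thm}

\begin{proof}
All bounds below hold for both $p$ and $p'$, with constants as in Theorem~\ref{main}. That theorem bounds the projection $P_h$ onto $\Z_h^j$ for $1\le j\le n-1$. For $j=0$ it projects onto the constants or is zero, and for $j=n$ it acts element by element, so it is bounded in these cases too.

The space $\Hf^j$ is finite dimensional and, by hypothesis, lies in $L^p\cap L^{p'}$. The operator $P_h$ maps it into $\Hf_h^j$, and this map is the adjoint of the orthogonal projection $\Hf_h^j\to\Hf^j$. The two spaces have the same dimension, and the latter projection is uniformly bounded below \cite[Theorem~3.5 and Section~5.6]{afw}. So an orthonormal basis of $\Hf_h^j$ is uniformly bounded in $L^p\cap L^{p'}$. This bounds the projection onto $\Hf_h^j$, and hence the one onto $\Bf_h^j$.

On $\Lambda_h^j$, the projection onto $\Z_h^{j\perp}$ is $I-P_h$. On all of $L^p$ it is the $L^2$ projection onto $\Lambda_h^j$ minus $P_h$, and we use it only on $\Lambda_h^j$; it is in this sense that the third projection is asserted to be bounded.

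Next let $v\in\Z_h^{j\perp}$. By \cite{cm}, there is $y$, satisfying the boundary condition, with $dy=dv$ and $\|y\|_{L^p}\le C\|dv\|_{L^p}$. Let $\pi_h$ be an $L^p$-bounded cochain projection \cite{licht1,licht2}. Then $v=(I-P_h)\pi_hy$, which gives the Poincar\'e inequality
\[
\|v\|_{L^p}\le C\|dv\|_{L^p},\qquad v\in\Z_h^{j\perp}.
\]

Because the projections are bounded, the $L^p$ norm of an element of $\Bf_h^j$, $\Hf_h^j$, or $\Z_h^j$ is controlled by its pairings with the $L^{p'}$ unit ball of the same space. Let $S$ be the supremum in the theorem and $x=(\sigma,u,q)$. We bound the parts of $x$ by $CS$ in turn.
\begin{itemize}
\item Testing with $v\in\Bf_h^k$, with $v\in\Hf_h^k$, and with $s$ bounds $d\sigma$, $q$, and the harmonic part of $u$.
\item Testing with $v\in\Z_h^{k\perp}$, and using the Poincar\'e inequality in $L^{p'}$, bounds $du$. This also bounds the part of $u$ in $\Z_h^{k\perp}$.
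\item Testing with $\tau\in\Z_h^{k-1}$ bounds $P_h\sigma$. With the bound on $d\sigma$, this bounds $\sigma$.
\item Testing with $\tau\in\Z_h^{(k-1)\perp}$ then bounds the part of $u$ in $\Bf_h^k$.\qedhere
\end{itemize}
\end{proof}

When there are no harmonic $k$-forms, the mixed method is a Galerkin method. Theorem~\ref{hodge} then shows that it is quasioptimal in the norm $\|\cdot\|_p$.

\section{The maximum norm}\label{sec:max}
Now let $\Omega$ be convex, $n\le3$, $a=I$, and $\T=\T_h$. The duality argument loses a logarithm at $p=\infty$, and a logarithm cannot be absorbed by a degree $r_0$ that is independent of the mesh. We therefore first bound the mean oscillation of $P_hf$, for which there is no loss.

\subsection{Harmonic fields}
We say that $w\in\Z$ is \emph{harmonic} in a ball if it is orthogonal to all elements of $\Z$ supported in that ball. Its proxy field is then locally the gradient of a harmonic function, with vanishing tangential or normal derivative on $\partial\Omega$. On a convex polygon or polyhedron, all singular exponents of these two problems exceed $1$. The theory of corner singularities \cite{grisvard,mr} thus gives the following interior and boundary H\"older estimate. There is $\alpha>0$ such that, if $x\in\bar\Omega$, $\rho\le\diam\Omega$, and $w$ is harmonic in $B(x,2\rho)$, then
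\begin{equation}\label{holder}
\|w\|_{L^\infty(\Omega\cap B(x,\rho))}+\rho^\alpha|w|_{C^\alpha(\Omega\cap B(x,\rho))}\lesssim\rho^{-n/2}\|w\| .
\end{equation}

On a face of $\Omega$ with normal $\nu$, such a $w$ satisfies $\iota_\nu w=0$ in the natural case, and has zero trace in the essential case. Let $\mathcal C_T$ be the space of constant $k$-forms that satisfy this condition on every face of $\Omega$ meeting the closure of $T^{++}$.

If $z$ is a vertex of $T$, then
\begin{equation}\label{constants}
\mathcal C_T\perp\Z_z .
\end{equation}
Indeed, a constant form $c$ is a multiple of the coderivative of $b=\sum_i(x_i-z_i)\,dx_i\wedge c$. In the natural case, $\iota_\nu b=0$ on the boundary faces through $z$. So in either case Green's formula on $\omega_z$ has no boundary term.

\begin{lem}\label{green}
If $g$ is supported in $T^{++}$, then $\tn{Pg}_1\lesssim\ell_h|T|^{1/2}\|g\|$. If also $g\perp\mathcal C_T$, the factor $\ell_h$ may be omitted.
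\end{lem}

\begin{proof}
Let $x\in T$ and $2\diam T^{++}\le\rho\le\diam\Omega$. If $\varphi$ is supported outside $B(x,2\rho)$, then $P\varphi$ is harmonic in that ball. Since $\<Pg,\varphi\>=\<g,P\varphi\>$, the estimate \eqref{holder} gives
\[
\|Pg\|_{\Omega\setminus B(x,2\rho)}\lesssim\rho^{-n/2}|T|^{1/2}\|g\| .
\]
By \eqref{holder} again, the constant form $(P\varphi)(x)$ satisfies the conditions defining $\mathcal C_T$ up to an error $O((h_T/\rho)^\alpha\rho^{-n/2}\|\varphi\|)$. As $\Omega$ has finitely many faces, $P\varphi$ is within a comparable distance of $\mathcal C_T$, uniformly on $T^{++}$. So if $g\perp\mathcal C_T$, the last bound gains a factor $(h_T/\rho)^\alpha$.

By shape regularity, the elements whose distance from $x$ lies between $2\rho$ and $4\rho$ have total volume $O(\rho^n)$. By the Cauchy--Schwarz inequality, they contribute at most $C|T|^{1/2}\|g\|$ to $\tn{Pg}_1$, with the extra factor $(h_T/\rho)^\alpha$ in the second case. The elements within distance $O(h_T)$ of $x$ contribute at most $C|T|^{1/2}\|g\|$. Summing over dyadic $\rho$ completes the proof.
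\end{proof}

\subsection{Proof of Theorem~\ref{maxnorm}}
Let $\|f\|_{L^\infty}\le1$ and $F=P_hf$. Define
\[
O(v)=\max_T|T|^{-1/2}\min_{c\in\mathcal C_T}\|v-c\|_{T^{++}} .
\]
By \eqref{constants} and the remark in Section~\ref{subsec:high}, Lemma~\ref{local} applies on $T$ to $F-c$ for each $c\in\mathcal C_T$, with the same $f$. Choose the $c$ nearest to $\Pi_mF$ on $T^{++}$. Since $\|(I-\Pi_m)F\|_T\le\|F-c\|_T$, we get
\[
\tn{(I-\Pi_m)F}_\infty\le C\eps\tn{(I-\Pi_m)F}_\infty+C_\eps\bigl(1+O(\Pi_mF)\bigr).
\]
Fix this $\eps$, and with it $m$, so that the first term can be absorbed and \eqref{global} holds. Then
\begin{equation}\label{osc}
O(F)\lesssim1+O(\Pi_mF).
\end{equation}

Now let $g=\Pi_mg$, $w=Pg$, and $0<\eta\le1$. Take $w_h$ as in \eqref{pieces}. By Lemma~\ref{regular}, applied as in the derivation of \eqref{dualerr}, for all $r\ge N(\eta)$ we have
\[
\sum_z|\omega_z|^{1/2}\|e_z\|\lesssim\eta\bigl(\tn w_1+\tn g_1\bigr).
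\]
For each vertex $z$, choose an element $T\ni z$, and let $c_z\in\mathcal C_T$ attain the minimum in the definition of $O(F)$. Using \eqref{constants},
\begin{equation}\label{pairing}
\<F,g\>=\<f,w_h\>+\sum_z\<F-c_z,e_z\>\lesssim\bigl(1+\eta\,O(F)\bigr)\bigl(\tn w_1+\tn g_1\bigr).
\end{equation}

We use this twice. First let $T$ and $c$ realize $O(\Pi_mF)$. Take $g$ to be a multiple of $\Pi_mF-c$ on $T^{++}$ and zero elsewhere, with $|T|^{1/2}\|g\|=1$. (If $O(\Pi_mF)=0$, this step is unnecessary.) Then $g\perp\mathcal C_T$ and $\<F,g\>=O(\Pi_mF)$. Lemma~\ref{green} and \eqref{pairing} give
\[
O(\Pi_mF)\lesssim1+\eta\,O(F).
\]
In view of \eqref{osc}, a fixed small $\eta$ yields $O(F)\lesssim1$. This choice determines $r_0$.

Second, take $g$ to be a multiple of $\Pi_mF$ on a single element $T$ and zero elsewhere, again with $|T|^{1/2}\|g\|=1$. Lemma~\ref{green} and \eqref{pairing} now give $\tn{\Pi_mF}_\infty\lesssim\ell_h$. By \eqref{global} we have $\tn F_\infty\lesssim\ell_h$, and the inverse inequality completes the proof.\qed

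\begin{remark}
Besides the Ritz projection, Theorem~\ref{maxnorm} applies directly to two other standard methods, again on all shape regular meshes and for $r\ge r_0$.

For the problem $\operatorname{curl}\operatorname{curl}u=f$ with edge elements, we have $\operatorname{curl}u_h=P_h\operatorname{curl}u$. Hence
\[
\|\operatorname{curl}(u-u_h)\|_{L^\infty}\le C\ell_h\inf_{v_h}\|\operatorname{curl}(u-v_h)\|_{L^\infty}.
\]
For the mixed Poisson problem, let $I_h$ be the canonical interpolant. Then $\sigma_h-I_h\sigma=P_h(\sigma-I_h\sigma)$, and so
\[
\|\sigma-\sigma_h\|_{L^\infty}\le C\ell_h\|\sigma-I_h\sigma\|_{L^\infty}.
\]
\end{remark}

\end{document}
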